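\documentclass[a4paper]{amsart}
\usepackage{amssymb,esint}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The Spectral Radius Conjecture and the Conical Defect]{Kenig's Spectral Radius Conjecture on Lipschitz Domains with Square Integrable Conical Defect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the double layer operator has essential spectral radius less than $1/2$ in $L^2$ on every bounded Lipschitz domain in $\R^n$ that satisfies the classical condition of Kr\'al and Burago--Maz'ya. Thus Kenig's conjecture, which is false in general, holds wherever the double layer method for continuous densities is available. In particular it holds for all subanalytic and all piecewise $C^{1,s}$ Lipschitz domains. We derive this from a more general criterion: the exponential integrability of a square function that measures how far the boundary is from being a cone.
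\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded Lipschitz domain with boundary $\Gamma$, outer normal $\nu$ and surface measure $\sigma$. The double layer operator
\[
Kf(X)=\frac1{|S^{n-1}|}\,\mathrm{p.v.}\int_\Gamma\frac{(X-Y)\cdot\nu(Y)}{|X-Y|^n}f(Y)\,d\sigma(Y)
\]
was first studied on continuous functions, by C. Neumann and J. Radon. The scope of that approach was determined by J. Kr\'al \cite{Kral} and by Yu. Burago and V. Maz'ya \cite{BM}. The double layer potentials of all continuous densities extend continuously to $\overline\Omega$ if and only if
\begin{equation}\label{eq:Kral}
\sup_{X\in\Gamma}\int_\Gamma\frac{|(X-Y)\cdot\nu(Y)|}{|X-Y|^n}\,d\sigma(Y)<\infty .
\end{equation}
On $L^2(\Gamma)$ the operator $K$ is bounded for every Lipschitz domain, by the theorem of R. Coifman, A. McIntosh and Y. Meyer \cite{CMM}, and $\pm\frac12-K$ are Fredholm operators, by the work of G. Verchota \cite{Ver}. C. Kenig \cite[Problem 3.2.12]{Ken} asked whether the associated integral equations can be solved by the Neumann series. Equivalently, is the essential spectral radius of $K$ on $L^2(\Gamma)$ less than $\frac12$?

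This is known as the spectral radius conjecture. It holds for convex and locally convex domains \cite{FSS,CL}, for domains whose normal is continuous or has small oscillation \cite{FJR,Hof,Mit,HMT}, for curvilinear polygons \cite{She}, and for Lipschitz polyhedra in $\R^3$ \cite{Els}. S. Chandler-Wilde, R. Hagger, K.-M. Perfekt and J. Virtanen \cite{CHPV}, who survey these results, added the locally conformal $C^{1,s}$ deformations of such polyhedra. Recently M. Colbrook and S. Sadeghi \cite{CS} disproved the general conjecture in every dimension. The problem is therefore to find a property of the boundary that makes it true. To our knowledge it has remained open even for semialgebraic Lipschitz domains in $\R^3$.

Our main result, Theorem \ref{thm:main}, is that the conjecture holds in all dimensions under \eqref{eq:Kral}, and even under the weaker condition
\begin{equation}\label{eq:square}
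\sup_{X\in\Gamma}\int_\Gamma\frac{|(X-Y)\cdot\nu(Y)|^2}{|X-Y|^{n+1}}\,d\sigma(Y)<\infty .
\end{equation}
The integrand, familiar from the monotonicity formula for minimal surfaces, vanishes if $\Gamma$ is a cone with vertex $X$. Our bound for the essential spectral radius depends only on $n$ and the Lipschitz constant, and not on the size of the supremum. The result follows from Theorem \ref{thm:type}, which only requires a smaller square function to be exponentially integrable. That theorem also covers the Lipschitz domains with small constant or with normal in $VMO$.

As a consequence, the conjecture is true whenever $\Gamma$ can be covered by finitely many $C^{1,s}$, convex or subanalytic hypersurfaces, see Proposition \ref{prop:examples}. Nothing is assumed about the way in which they meet. A simple example is the graph of $\min\{|x_1|,x_2^2\}$. Near the origin it is not convex, its normal has jumps of fixed size, and it is not $C^1$-diffeomorphic to a cone.

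Our use of dilations and the conormal symbol has a parallel in the work of P. T. P. Lopes and E. Schrohe \cite{LS} on spectral invariance on conic manifolds with boundary. They concentrate test functions by dilations and pass to the limit in an a priori estimate. This leads to the boundary symbol at a smooth point and to the conormal symbol, in the sense of Kondratiev's theory \cite{Kon}, at a conical point. Slowly growing losses are absorbed by a gain of a power of the dilation parameter. Our argument runs in the opposite direction, from the symbols to the estimate, and at every point and every scale, since our boundaries have no fixed local model. The conormal symbol yields a power gain near the approximate vertices. On flat parts there is no gain, and the loss has to be removed by a martingale argument.

Several ideas are borrowed. The analysis of cones and wedges in Lemma \ref{lem:hom} is of the kind used for polyhedra by J. Elschner \cite{Els}. That vertices cluster along affine subspaces is the cone splitting principle, see J. Cheeger and A. Naber \cite{CN}. We prove excess decay by compactness as in \cite{AL}, and sum it against a Carleson measure as in \cite{DLM}. Our square function is a conical relative of those of J. Dorronsoro \cite{Dor} and P. Jones \cite{Jon}, and the final summation is a Bellman function argument, cf.\ \cite{NTV}. We do not claim that our criterion is necessary.

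\section{The double layer operator on Lipschitz graphs}

We fix $n\ge2$ and $L\ge1$ and put $d=n-1$. Unless stated otherwise, constants depend only on $n$ and $L$. Open balls in $\R^d$ and $\R^n$ are denoted by $B_r(x)$ and $\mathbf B_r(X)$, respectively. The dot product on $\C^n$ is bilinear.

For an $L$-Lipschitz function $\varphi:\R^d\to\R$ we write
\[
\hat x=(x,\varphi(x)),\qquad N=(-\nabla\varphi,1),\qquad\Omega_\pm=\{(x,x_n);\ \pm(x_n-\varphi(x))>0\}.
\]
Given $g\in L^2_{\rm loc}(\R^d)$, the distribution $g\delta_\varphi$ on $\R^n$ is $\eta\mapsto\int g(x)\eta(\hat x)\,dx$. In particular $\nabla1_{\Omega_+}=N\delta_\varphi$.

\begin{defn}
We set
\[
E_x(y)=(\hat y-\hat x)\cdot N(y)=\varphi(y)-\varphi(x)-(y-x)\cdot\nabla\varphi(y).
\]
The double layer operator of $\Omega_+$, written on $L^2(\R^d)$, is
\[
K_\varphi f(x)=\frac1{|S^{n-1}|}\,\mathrm{p.v.}\int_{\R^d}\frac{E_x(y)}{|\hat x-\hat y|^n}f(y)\,dy .
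\]
The single layer potential of a compactly supported $g\in L^2(\R^d)$ is the convolution $u$ of $g\delta_\varphi$ with the fundamental solution of $\Delta$.
\end{defn}

We shall use the following known facts, see \cite{CMM,Ver} and, for graphs, \cite[Chapter 15]{MC}.

\begin{thm}\label{thm:known}
There is a constant $M\ge1$ with the following properties.

{\rm1) (Continuity)} $\|K_\varphi\|\le M$ on $L^2(\R^d)$.

{\rm2) (Jump relations)} The single layer potential $u$ of $g$ belongs to $H^1_{\rm loc}(\R^n)$, and $\nabla u\in L^2(\R^n)$ if $\int g=0$. The nontangential maximal function of $\nabla u$ is in $L^2$. The nontangential limits $\nabla u_\pm$ from $\Omega_\pm$ exist almost everywhere, and $N\cdot\nabla u_\pm=(\pm\frac12+K_\varphi^*)g$.

{\rm3) (Rellich estimate)} $\|g\|_{L^2}\le M\|(\pm\frac12-K_\varphi^*)g\|_{L^2}$ for all $g\in L^2(\R^d)$.
\end{thm}

For $z\in\C$ let $a=a_{\varphi,z}$ be the function equal to $a_\pm=z\mp\frac12$ on $\Omega_\pm$. By item 2),
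\begin{equation}\label{eq:pde}
\dv(a\nabla u)=f\delta_\varphi,\qquad\text{where }f=(z-K_\varphi^*)g .
\end{equation}
We measure $f$, $\nabla\varphi$ and $E_x$ in a local, scale invariant $H^{-1/2}$-norm.

\begin{defn}
For $F\in L^2(B_r(x))$, scalar or vector valued, let
\[
\|F\|_{x,r}=\sup\Big\{\Big|\int F(x+ry)\eta(y)\,dy\Big|;\ \eta\in C_c^\infty(B_1(0)),\ \|\eta\|_{H^{1/2}(\R^d)}\le1\Big\}.
\]
By $[F]_{x,r}$ we denote the minimum of $\|F-c\|_{x,r}$ over all constants $c$.
\end{defn}

\begin{defn}
Let $\varphi$ be Lipschitz on an open set $O\subset\R^d$. For $B_r(x)\subset O$ we define the \emph{conical defect} and its square function by
\[
\gamma(x,r)=\frac1r\|E_x\|_{x,r},\qquad J_\varphi(x,r)=\int_0^r\gamma(x,s)^2\,\frac{ds}s .
\]
For $\lambda>0$ we call $\varphi$ \emph{$\lambda$-conical} on $O$ if
\[
\sup\Big\{\fint_{B_r(x)}e^{\lambda J_\varphi(y,r)}\,dy;\ B_{2r}(x)\subset O\Big\}<\infty .
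\]
\end{defn}

Note that $\gamma$ is continuous in $x$. Moreover, $E_x$ vanishes on a ball containing $x$ exactly when $\varphi-\varphi(x)$ is positively homogeneous of degree one about $x$ in that ball. The remainder of the section is devoted to the following theorem.

\begin{thm}\label{thm:graph}
There are $\lambda>0$ and $\kappa<\frac12$, depending only on $n$ and $L$, such that the spectral radius of $K_\varphi$ on $L^2(\R^d)$ is at most $\kappa$ for every $L$-Lipschitz function $\varphi$ that is $\lambda$-conical on $\R^d$.
\end{thm}

\subsection{Sobolev-space preliminaries}

\begin{lem}\label{lem:norms}
The local norms have the following properties.

{\rm1)} $\|F\|_{x,r}^2\le r^{-d}\int_{B_r(x)}|F|^2$.

{\rm2)} If $B_s(y)\subset B_r(x)$, then $\|F\|_{y,s}\le C\|F\|_{x,r}$ and $[F]_{y,s}\le C[F]_{x,r}$, where $C$ depends only on $n$ and an upper bound for $r/s$.

{\rm3)} If $F\in BMO(\R^d)$, then $[F]_{x,r}^2\,dx\,dr/r$ is a Carleson measure of norm at most $C_n\|F\|_{BMO}^2$.

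{\rm4)} For $f\in L^2(\R^d)$ put $\mathcal D(x,r)=[f]_{x,r}^2+[\nabla\varphi]_{x,r}^2\|f\|_{x,r}^2$. Then
\[
\int_0^\infty\!\!\int_{\R^d}\mathcal D(x,r)\,dx\,\frac{dr}r\le C\|f\|_{L^2}^2 .
\]
\end{lem}

\begin{proof}
Item 1) is the Cauchy--Schwarz inequality, and 2) follows by rescaling the test function.

Next choose $\chi\in C_c^\infty(\R^d)$ equal to $1$ on $B_1(0)$. For $F\in L^2$, the number $[F]_{x,r}$ is at most the $H^{-1/2}(\R^d)$-norm of $y\mapsto\chi(y)(F(x+ry)-\chi(rD)F(x))$. We have
\[
\big\|\chi(y)\big(e^{iry\cdot\xi}-\chi(r\xi)\big)\big\|^2_{H^{-1/2}(\R^d_y)}\le C_n\min\{|r\xi|^2,|r\xi|^{-1}\}.
\]
Plancherel's theorem in $x$ therefore gives
\begin{equation}\label{eq:LP}
\int_0^\infty\!\!\int_{\R^d}[F]_{x,r}^2\,dx\,\frac{dr}r\le C_n\|F\|_{L^2}^2 .
\end{equation}
For 3), apply this to $(F-\fint_{2B}F)1_{2B}$, where $B$ is any ball.

For 4), testing with a fixed $\eta$ of integral one shows that $\|f\|_{x,r}\le C[f]_{x,r}+C\fint_{B_r(x)}|f|$. Since $[\nabla\varphi]_{x,r}\le C$, the terms containing $[f]_{x,r}$ are controlled by \eqref{eq:LP}. The remaining one is controlled by 3), Carleson's embedding theorem and the maximal theorem.
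\end{proof}

All our limits under dilations will be taken by means of the next lemma.

\begin{lem}\label{lem:compact}
Let $D\subset\R^n$ be a ball. Let $\varphi_k\to\varphi$ locally uniformly, where the $\varphi_k$ are $L$-Lipschitz, and let $z_k\to z\notin[-\frac12,\frac12]$. Put $a_k=a_{\varphi_k,z_k}$ and $a=a_{\varphi,z}$. Suppose that $F_k$ is bounded in $L^2(D,\C^n)$ and that
\[
\curl F_k\to0,\qquad\dv(a_kF_k)\to0\qquad\text{in }H^{-1}(D).
\]
Then a subsequence converges in $L^2_{\rm loc}(D)$ to $\nabla w$, where $w\in H^1(D)$ and $\dv(a\nabla w)=0$.
\end{lem}

\begin{proof}
We may assume that $F_k\to F$ weakly. As $a_k\to a$ boundedly and almost everywhere, $a_kF_k\to aF$ weakly. Hence $F=\nabla w$ with $\dv(a\nabla w)=0$. The div--curl lemma \cite{Mur} states that the scalar product of two weakly convergent sequences in $L^2$ converges, in the sense of distributions, to the product of the limits, provided that the divergences of the first and the curls of the second are precompact in $H^{-1}$. Applied to $a_kF_k$ and $\overline{F_k}$, it yields $\int\chi a_k|F_k-F|^2\to0$ for all $\chi\in C_c^\infty(D)$. Since $z\notin[-\frac12,\frac12]$, there is an $\omega\in\C$ with $\re(\omega a_k)\ge1$ for large $k$. The strong convergence follows.
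\end{proof}

\subsection{The conormal symbol on cones and wedges}

Let $\mathcal C_2$ be the set of $L$-Lipschitz functions on $\R^d$ that are positively homogeneous of degree one. Let $\mathcal C_1\subset\mathcal C_2$ consist of those whose derivatives along some $(d-1)$-dimensional subspace are constant. The graphs of the latter are wedges or hyperplanes. Both sets are compact for locally uniform convergence.

\begin{lem}\label{lem:hom}
Let $j\in\{1,2\}$, $\varphi\in\mathcal C_j$, $|z|\ge\frac12$ and $z\ne\pm\frac12$. Let $w\in H^1_{\rm loc}(\R^n)$ solve $\dv(a\nabla w)=0$. If $\nabla w\ne0$ is homogeneous of degree $\zeta-1\in\C$, then $\re\zeta>1-\frac j2$.
\end{lem}

\begin{proof}
Write $\zeta=s+i\tau$. As $\nabla w\in L^2_{\rm loc}$, we have $s>1-\frac n2$, and so $s+n-2>0$.

In a {\bf first step} we show that $s>0$. The function $X\cdot\nabla w-\zeta w$ is constant. If $\zeta=0$, then $n\ge3$ and $w=c\log|X|+v(X/|X|)$, where
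\[
\dv_S(a\nabla_Sv)+c(n-2)a=0\quad\text{on }S^{n-1}.
\]
Integration gives $c=0$. Testing with $\bar v$ then gives $\nabla w=0$, which is excluded. Hence $\zeta\ne0$, and after adding a constant we have $w=|X|^\zeta v(X/|X|)$. Here $0\ne v\in H^1(S^{n-1})$ lies in the kernel of the conormal symbol
\[
v\mapsto\dv_S(a\nabla_Sv)+\zeta(\zeta+n-2)av .
\]
It follows that $\int a|\nabla_Sv|^2=\zeta(\zeta+n-2)\int a|v|^2$. Both integrals are combinations of $a_+$ and $a_-$ with nonnegative coefficients, and the second is not zero. Since
\[
\re(a_+\overline{a_-})=|z|^2-\tfrac14\ge0,
\]
their quotient has nonnegative real part. Thus $s(s+n-2)\ge\tau^2$, and therefore $s>0$.

In a {\bf second step} let $\varphi\in\mathcal C_1$, and suppose that $0<s\le\frac12$. The coefficient $a$ is invariant under translations along an $(n-2)$-dimensional edge. By difference quotients and Caccioppoli's inequality, each derivative of $w$ along the edge is a solution in $H^1_{\rm loc}$. It is homogeneous of degree $\zeta-1$. By the first step it is constant, hence zero. So $w=r^\zeta v(t)$ in polar coordinates $(r,t)$, $|t|\le\pi$, of the plane orthogonal to the edge. We may assume that $\Omega_+$ is given by $|t|<\vartheta/2$, where $0<\vartheta<2\pi$, and, by symmetry, that $v$ is even or odd.

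In the even case, $v$ is a multiple of $\cos\zeta t$ on $[0,\vartheta/2]$ and of $\cos\zeta(\pi-t)$ on $[\vartheta/2,\pi]$. In the odd case the cosines are replaced by sines. The continuity of $v$ and $av'$ at $\vartheta/2$ is a linear system for the two coefficients. Its determinant vanishes only if
\[
2z\sin\pi\zeta=\pm\sin(\pi-\vartheta)\zeta .
\]
However, $|\sin b\zeta|^2=\sin^2bs+\sinh^2b\tau$ is strictly increasing in $b\in[0,\pi]$, because $0<s\le\frac12$. This contradicts $|z|\ge\frac12$.
\end{proof}

With $M$ from Theorem \ref{thm:known}, let
\[
Z_0=\big\{z\in\C;\ \tfrac12\le|z|\le M,\ |z-\tfrac12|\ge\tfrac1M,\ |z+\tfrac12|\ge\tfrac1M\big\}.
\]

\begin{prop}\label{prop:decay}
There are a compact neighborhood $Z\subset\C\setminus[-\frac12,\frac12]$ of $Z_0$ and constants $\alpha\in\,]0,1]$ and $C$, all depending only on $n$ and $L$, with the following property. If $\varphi\in\mathcal C_j$, $z\in Z$ and $w\in H^1(\mathbf B_1(0))$ solves $\dv(a\nabla w)=0$, then
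\[
t^{-n}\int_{\mathbf B_t(0)}|\nabla w|^2\le Ct^{2\alpha-j}\int_{\mathbf B_1(0)}|\nabla w|^2,\qquad0<t\le1 .
\]
\end{prop}

\begin{proof}
The gradients of such solutions form a closed subspace of $L^2(\mathbf B_1(0),\C^n)$. On it we consider the dilations $T_tF(X)=F(tX)$, $0<t\le1$. They are strongly continuous in $t$ and satisfy $T_sT_t=T_{st}$ and $\|T_t\|\le t^{-n/2}$. We have to show that $\|T_t\|\le Ct^{\alpha-j/2}$. For $t<1$, Lemma \ref{lem:compact} implies that $T_t$ is compact and that $\|T_t\|$ is an upper semicontinuous function of $(\varphi,z)\in\mathcal C_j\times(\C\setminus[-\frac12,\frac12])$.

Fix $(\varphi,z)\in\mathcal C_j\times Z_0$. If the spectral radius of $T_{1/2}$ is positive, choose an eigenvalue of maximal modulus. Its eigenspace is finite-dimensional and invariant under all $T_t$. Hence it contains an $F\ne0$ with $T_tF=t^{\zeta-1}F$ for all $t$ and some $\zeta\in\C$. We extend $F$ to $\R^n$ by homogeneity. By Lemma \ref{lem:hom}, the spectral radius $2^{1-\re\zeta}$ is less than $2^{j/2}$.

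In any case there is thus a $t_0<1$ with $\|T_{t_0}\|<\frac12t_0^{-j/2}$. This inequality persists in a neighborhood of $(\varphi,z)$. By iteration it gives $\|T_t\|\le Ct^{\alpha-j/2}$ in that neighborhood, with $t_0^\alpha=\frac12$. Finitely many such neighborhoods cover $\mathcal C_j\times Z_0$. They also cover $\mathcal C_j\times Z$, if $Z$ is a sufficiently small neighborhood of $Z_0$.
\end{proof}

From now on $Z$ and $\alpha$ are fixed, and we put
\[
\theta=\alpha/2,\qquad p=(1-\theta)^{-1}\in\,]1,2],\qquad R=16(1+L).
\]

\subsection{The passage from one scale to the next}

In this subsection $\varphi$ is an arbitrary $L$-Lipschitz function, $z\in Z$, and $g$, $u$, $f$ are as in \eqref{eq:pde}. We compare the scales $r$ and $\rho r$, where $\rho\in\,]0,\frac18]$ will be chosen later. Constants that may depend on $\rho$ are written $C_\rho$.

Fix $0\le\psi\in C_c^\infty(B_1(0))$ with $\int\psi=1$, and write $L^p(\psi)$ for $L^p(\psi(y)dy)$. Let $Y_0,Y_1,\dots$ be independent random vectors with density $\psi$, and let $\Phi$ be the density of $\sum_{k\ge0}\rho^kY_k$. It is the convolution of $\psi$ with a probability measure. Hence $\Phi\in C_c^\infty(B_2(0))$, and its derivatives are bounded independently of $\rho$. The averages $\langle F\rangle_{x,r}=\int F(x+ry)\Phi(y)\,dy$ have the martingale property
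\begin{equation}\label{eq:mart}
\langle F\rangle_{x,r}=\int\langle F\rangle_{x+ry,\rho r}\,\psi(y)\,dy .
\end{equation}
For $m\in\R^d$ and $\xi=(\xi',\xi_n)\in\C^n$ let $\mathcal M(m)\xi=(\xi'+\xi_nm,\ \xi_n-m\cdot\xi')$. The matrix $\mathcal M(m)-1$ is real, antisymmetric and linear in $m$. In particular $|\mathcal M(m)\xi|\ge|\xi|$.

\begin{defn}
Let $D(x,r)=\mathbf B_{Rr}(\hat x)$, and let $\xi_\pm(x,r)$ be the mean value of $\nabla u$ over $D(x,r)\cap\Omega_\pm$. We define
\begin{align*}
U(x,r)^2&=r^{-n}\int_{D(x,r)}|\nabla u|^2,\\
h(x,r)^2&=r^{-n}\sum_\pm\int_{D(x,r)\cap\Omega_\pm}|\nabla u-\xi_\pm(x,r)|^2,\\
A_\pm(x,r)&=\big\langle\mathcal M(\nabla\varphi)\nabla u_\pm\big\rangle_{x,r},\\
b(x,r)&=\min\big\{\gamma(y,2Rr)^2;\ |y-x|\le2\rho r\big\},
\end{align*}
and we write $\xi=(\xi_+,\xi_-)$ and $A=(A_+,A_-)$.
\end{defn}

Equation \eqref{eq:pde} is preserved if we replace $\varphi$, $u$, $f$ by $r^{-1}(\varphi(x+r\,\cdot)-\varphi(x))$, $r^{-1}u(\hat x+r\,\cdot)$, $f(x+r\,\cdot)$. This substitution carries the quantities at $(x,r)$ to those at $(0,1)$. We therefore work at $(0,1)$, assume that $\varphi(0)=0$, and omit the argument $(0,1)$. We also abbreviate
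\[
\beta=[\nabla\varphi]_{0,R},\qquad[f]=[f]_{0,R},\qquad\|f\|=\|f\|_{0,R}.
\]
The trace theorem on Lipschitz graphs gives
\begin{equation}\label{eq:trace}
\|F\delta_\varphi\|_{H^{-1}(D)}\le C\|F\|_{0,R}.
\end{equation}
A convenient test function is $\tilde\Phi(x,x_n)=\Phi(x)\max\{0,1-|x_n-\varphi(x)|\}$. It is Lipschitz, has compact support in $D$, and its trace on the graph is $\Phi$.

\begin{lem}\label{lem:A}
We have $|A_\pm-\mathcal M(\langle\nabla\varphi\rangle_{0,1})\xi_\pm|\le Ch$ and $C^{-1}U^2\le|A|^2+h^2\le CU^2$.
\end{lem}

\begin{proof}
The function $w=u-\xi_\pm\cdot X$ is harmonic in $\Omega_\pm$, and the difference to be estimated is $\langle\mathcal M(\nabla\varphi)\nabla w_\pm\rangle_{0,1}$. The components of $\mathcal M(\nabla\varphi)\nabla w$ have the form $N\cdot V$, where $V$ is one of the divergence free fields $\partial_iw\,e_n-\partial_nw\,e_i$, $i\le d$, and $\nabla w$. By the divergence theorem,
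\[
\Big|\int\Phi\,N\cdot V_\pm\,dx\Big|=\Big|\int_{\Omega_\pm}V\cdot\nabla\tilde\Phi\Big|\le Ch .
\]
The second assertion follows, since $U^2$ is comparable to $|\xi|^2+h^2$.
\end{proof}

We first compare $u$ with solutions for a flat interface.

\begin{lem}\label{lem:flat}
There is a constant $C_0$, independent of $\rho$, such that for $|y|\le1$
\[
|\xi(y,\rho)-\xi|+\rho^{-1}h(y,\rho)\le C_0h+C_\rho\big(\beta U+[f]\big).
\]
\end{lem}

\begin{proof}
For a vector field $F$ on $D$, let $S(F)$ be the expression $|\xi(y,\rho)|+\rho^{-1}h(y,\rho)$ formed with $F$ in place of $\nabla u$. It is a seminorm, it only involves $F$ on $\frac12D$, and $S(F)\le C_\rho\|F\|_{L^2(D)}$. We identify a pair $\eta=(\eta_+,\eta_-)$ of vectors with the field equal to $\eta_\pm$ on $\Omega_\pm$. The left hand side of the assertion is then $S(\nabla u-\xi)$. For every pair $\eta$,
\begin{equation}\label{eq:divcurl}
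\begin{aligned}
\curl(\nabla u-\eta)&=-N\wedge(\eta_+-\eta_-)\,\delta_\varphi,\\
\dv\big(a(\nabla u-\eta)\big)&=\big(f-N\cdot(a_+\eta_+-a_-\eta_-)\big)\,\delta_\varphi .
\end{aligned}
\end{equation}

In a {\bf first step} we correct $\xi$. Let $N_0=\langle N\rangle_{0,1}$ and $f_0=\langle f\rangle_{0,1}$, so that $\|N-N_0\|_{0,R}\le C\beta$ and $\|f-f_0\|_{0,R}\le C[f]$. Taking $\eta=\xi$ in \eqref{eq:divcurl} and testing with $\tilde\Phi$, we find
\[
|N_0\wedge(\xi_+-\xi_-)|+|f_0-N_0\cdot(a_+\xi_+-a_-\xi_-)|\le Ch .
\]
Now put $\eta_-=\xi_-$ and $\eta_+=\xi_-+tN_0$, with $t$ determined by $N_0\cdot(a_+\eta_+-a_-\eta_-)=f_0$. Both $N_0\wedge(\eta_+-\xi_+)$ and $N_0\cdot(\eta_+-\xi_+)$ are bounded by $Ch$. Hence $|\eta-\xi|\le Ch$ and $|\eta|\le CU$. By \eqref{eq:divcurl} and \eqref{eq:trace}, the field $F=\nabla u-\eta$ satisfies
\begin{equation}\label{eq:F}
\begin{gathered}
\|F\|_{L^2(D)}\le Ch,\qquad S(\nabla u-\xi)\le S(F)+Ch,\\
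\|\curl F\|_{H^{-1}(D)}+\|\dv(aF)\|_{H^{-1}(D)}\le C\big(\beta U+[f]\big).
\end{gathered}
\end{equation}

In a {\bf second step} we fix $C_0$ and $\rho$ and suppose that the assertion fails with $C_\rho=k$ for some $\varphi_k$, $z_k$, $u_k$, $y_k$, $k=1,2,\dots$. Then $h_k\ne0$, and we normalize $h_k=1$. The left hand sides are bounded, so $\beta_kU_k+[f_k]\to0$. As $U_k\ge1$, also $\beta_k\to0$. Along a subsequence, $y_k$ and $z_k$ converge, and $\varphi_k$ converges to a function that is linear on $B_R(0)$. By \eqref{eq:F} and Lemma \ref{lem:compact}, we may assume that $F_k\to\nabla w$ in $L^2_{\rm loc}(D)$, where $\dv(a\nabla w)=0$ and $\|\nabla w\|_{L^2(D)}\le C$.

Choose orthonormal coordinates $(x',t)$ in which the limiting interface is $\{t=0\}$. The functions
\[
w(x',t)-w(x',-t)\qquad\text{and}\qquad a_+w(x',|t|)+a_-w(x',-|t|)
\]
are harmonic in $D$. Since $a_++a_-=2z$ is bounded away from zero, $|\nabla w|+|\nabla^2w|\le C$ on both halves of $\frac12D$. Consequently $\limsup S(F_k)\le C$. By \eqref{eq:F}, the upper limit of the left hand sides is then at most a constant that depends neither on $\rho$ nor on $C_0$. If $C_0$ exceeds it, we have a contradiction.
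\end{proof}

The conormal symbol enters through the next lemma. It provides a power gain near the points at which the graph is much closer to a cone than to a plane.

\begin{lem}\label{lem:gain}
There is a constant $C_1$, independent of $\rho$, and for each $\rho$ there is an $\varepsilon>0$, such that the set $G=\{y\in B_1(0);\ b(y,1)<\varepsilon^2\beta^2\}$ satisfies
\[
\big\|1_G\,U(\cdot,\rho)^2\big\|_{L^p(\psi)}\le C_1\rho^\alpha U^2+C_\rho\|f\|^2 .
\]
\end{lem}

\begin{proof}
Fix $C_1$ and $\rho$, and suppose that the inequality fails with $\varepsilon=1/k$ and $C_\rho=k$ for some $\varphi_k$, $z_k$, $u_k$. Then $G_k\ne\emptyset$, so $\beta_k>0$. We normalize $U_k=1$. The left hand sides are at most $\rho^{-n}$, and hence $\|f_k\|\to0$. By \eqref{eq:trace} and Lemma \ref{lem:compact} we may assume that $\varphi_k\to\varphi$, $z_k\to z$ and $\nabla u_k\to\nabla w$ in $L^2_{\rm loc}(D)$, where $\dv(a\nabla w)=0$ and $\|\nabla w\|_{L^2(D)}\le1$. We may also assume that the nonempty compact sets
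\[
H_k=\{y;\ |y|\le2,\ \gamma_k(y,2R)\le\beta_k/k\}
\]
converge in the Hausdorff metric to a set $H$. Let $V$ be the affine hull of $H$. We shall use the identity
\begin{equation}\label{eq:split}
E_{y'}-E_y=(y'-y)\cdot\nabla\varphi+\varphi(y)-\varphi(y'),
\end{equation}
which holds for every Lipschitz function.

We claim that $V\ne\R^d$. Otherwise there are points $y_{0,k},\dots,y_{d,k}\in H_k$ with affinely independent limits. By \eqref{eq:split} and item 2) of Lemma \ref{lem:norms},
\[
[(y_{i,k}-y_{0,k})\cdot\nabla\varphi_k]_{0,R}\le C\beta_k/k,\qquad i=1,\dots,d.
\]
Hence $\beta_k=O(\beta_k/k)$, which is impossible. Thus $j=\min\{2,d-\dim V\}$ is $1$ or $2$.

Let $y\in H$. Since $\beta_k\le C$, passing to the limit in the sense of distributions gives $E_y=0$ on $B_R(0)$ for the function $\varphi$. By \eqref{eq:split}, the derivatives of $\varphi$ along $V$ are constant on $B_R(0)$. So $\varphi$ agrees on $B_R(0)$ with $\varphi(y)+\varphi_0(\cdot-y)$ for some $\varphi_0\in\mathcal C_j$. Proposition \ref{prop:decay}, applied in $\mathbf B_{R/2}(\hat y)\subset\frac34D$, yields
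\[
\rho^{-n}\int_{\mathbf B_{2R\rho}(\hat y)}|\nabla w|^2\le C\rho^{2\alpha-j},\qquad y\in H.
\]
For large $k$, every $x\in G_k$ is within distance $3\rho$ of some $y\in H$, and then $D_k(x,\rho)\subset\mathbf B_{2R\rho}(\hat y)$. Therefore $U_k(\cdot,\rho)^2\le C\rho^{2\alpha-j}$ on $G_k$ for large $k$. Moreover $G_k$ lies in the $3\rho$-neighborhood of $V$, so $|G_k|\le C\rho^j$. The left hand side is thus eventually at most
\[
C\rho^{j/p+2\alpha-j}=C\rho^{2\alpha-j\theta}\le C\rho^\alpha,
\]
with $C$ independent of $\rho$ and $C_1$. For $C_1>C$ this is a contradiction.
\end{proof}

We now combine the two lemmas into an estimate with constant exactly one.

\begin{prop}\label{prop:step}
There are positive constants $\Lambda$, $\rho$, $\mu$ and $C$, depending only on $n$ and $L$, such that $\Psi=|A|^2+\Lambda h^2$ satisfies
\[
\big\|e^{-\mu b(x+r\cdot,\,r)}\,\Psi(x+r\,\cdot,\rho r)\big\|_{L^p(\psi)}\le\Psi(x,r)+C\,\mathcal D(x,Rr)
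\]
for all $x\in\R^d$ and $r>0$.
\end{prop}

\begin{proof}
We take $(x,r)=(0,1)$ and write $\Psi'=\Psi(\cdot,\rho)$. For $|y|\le1$ we have $|\langle\nabla\varphi\rangle_{y,\rho}-\langle\nabla\varphi\rangle_{0,1}|\le C_\rho\beta$. Together with Lemma \ref{lem:A}, applied at $(0,1)$ and at $(y,\rho)$, and Lemma \ref{lem:flat}, this gives
\[
|A(y,\rho)-A|\le\delta:=C_2h+C_\rho\big(\beta U+[f]\big),
\]
with $C_2\ge1$ independent of $\rho$. By \eqref{eq:mart}, $A(\cdot,\rho)-A$ has mean zero with respect to $\psi\,dy$. Expanding the fourth power, we obtain
\[
\int|A(y,\rho)|^4\psi(y)\,dy\le|A|^4+6|A|^2\delta^2+4|A|\delta^3+\delta^4\le\big(|A|^2+4\delta^2\big)^2 .
\]
We put $\Lambda=16C_2^2$. As $p\le2$, another application of Lemma \ref{lem:flat} yields
\[
\|\Psi'\|_{L^p(\psi)}\le|A|^2+\big(\tfrac12+2C_0^2\rho^2\big)\Lambda h^2+C_\rho\big(\beta U+[f]\big)^2 .
\]
By Lemma \ref{lem:A}, $\Psi$ is comparable to $U^2$ at every point and scale, with constants independent of $\rho$. In view of Lemma \ref{lem:gain}, we can therefore fix $\rho$ so small that
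\begin{align*}
\|\Psi'\|_{L^p(\psi)}&\le(1+C_3\beta^2)\Psi+C[f]^2,\\
\|1_G\Psi'\|_{L^p(\psi)}&\le\tfrac12\Psi+C\|f\|^2 .
\end{align*}
This also fixes $\varepsilon$. Let $\mu=2C_3\varepsilon^{-2}$ and $s=\exp(-2C_3\beta^2)$. By the definition of $G$, we have $e^{-\mu b(\cdot,1)}\le s+(1-s)1_G$ on $B_1(0)$. Hence
\[
\|e^{-\mu b(\cdot,1)}\Psi'\|_{L^p(\psi)}\le\Big(s(1+C_3\beta^2)+\frac{1-s}2\Big)\Psi+C[f]^2+C(1-s)\|f\|^2 .
\]
The factor in front of $\Psi$ equals $\frac12+\frac12s(1+2C_3\beta^2)\le1$, and $1-s\le2C_3\beta^2$.
\end{proof}

\subsection{The spectral radius on a graph}

\begin{proof}[Proof of Theorem \ref{thm:graph}]
In a {\bf first step} we construct a weight that compensates the factor $e^{-\mu b}$. Given $(x,r)$, consider the random points $x_0=x$, $x_{k+1}=x_k+\rho^krY_k$, and set
\[
W(x,r)=\mathbb E\exp\Big(\frac\mu\theta\sum_{k\ge0}b(x_{k+1},\rho^kr)\Big).
\]
The limit $x_\infty$ satisfies $|x_\infty-x_{k+1}|\le2\rho^{k+1}r$. The definition of $b$ and item 2) of Lemma \ref{lem:norms} show that
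\[
\sum_{k\ge0}b(x_{k+1},\rho^kr)\le\sum_{k\ge0}\gamma(x_\infty,2R\rho^kr)^2\le C_4J_\varphi(x_\infty,4Rr).
\]
We define $\lambda=C_4\mu/\theta$ and assume that $\varphi$ is $\lambda$-conical. The density of $x_\infty$ is at most $Cr^{-d}1_{B_{2r}(x)}$. Hence
\[
1\le W(x,r)\le W_*<\infty
\]
for all $x$ and $r$, where $W_*$ depends on $\varphi$. Conditioning on $Y_0$ gives
\begin{equation}\label{eq:W}
W(x,r)=\int e^{\mu b(x+ry,r)/\theta}\,W(x+ry,\rho r)\,\psi(y)\,dy .
\end{equation}

In a {\bf second step} we prove that
\begin{equation}\label{eq:lower}
\|g\|_{L^2}^2\le CW_*^\theta\,\|(z-K_\varphi^*)g\|_{L^2}^2,\qquad z\in Z,\ g\in L^2(\R^d).
\end{equation}
By density we may assume that $g$ has compact support and integral zero. We use H\"older's inequality with the exponents $1/\theta$ and $p$. Equation \eqref{eq:W} and Proposition \ref{prop:step} then imply that
\[
\int(W^\theta\Psi)(x+ry,\rho r)\,\psi(y)\,dy\le W(x,r)^\theta\big(\Psi(x,r)+C\,\mathcal D(x,Rr)\big).
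\]
Let $I(r)=\int(W^\theta\Psi)(x,r)\,dx$. Integration in $x$ gives
\[
I(\rho r)\le I(r)+CW_*^\theta\int\mathcal D(x,Rr)\,dx .
\]
Moreover,
\[
I(r)\le CW_*^\theta\int U(x,r)^2\,dx\le CW_*^\theta\,r^{-1}\|\nabla u\|_{L^2(\R^n)}^2,
\]
so $I(r)$ is finite and tends to zero as $r\to\infty$. We sum over $r=\rho^k$ and apply items 2) and 4) of Lemma \ref{lem:norms}. This shows that $I(\rho^k)\le CW_*^\theta\|f\|_{L^2}^2$ for all $k\in\mathbb Z$. By the jump relations, the last component of $A_+-A_-$ at $(x,r)$ is $\langle g\rangle_{x,r}$. Hence $\int|\langle g\rangle_{x,r}|^2dx\le2I(r)$, and \eqref{eq:lower} follows as $r=\rho^k\to0$.

Finally, by Theorem \ref{thm:known}, the operator $z-K_\varphi^*$ is also bounded below if $|z|>M$ or $|z\mp\frac12|<\frac1M$. These sets and the interior of $Z$ form an open set that contains $\{|z|\ge\frac12\}$ and depends only on $n$ and $L$. Its complement lies in a disc $\{|z|\le\kappa\}$ with $\kappa<\frac12$. A spectral value of maximal modulus is an approximate eigenvalue. So the spectral radius of $K_\varphi^*$, which equals that of $K_\varphi$, is at most $\kappa$.
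\end{proof}

\section{The double layer operator on bounded Lipschitz domains}

\begin{defn}
A bounded Lipschitz domain $\Omega\subset\R^n$ is of \emph{type} $(L,\lambda)$ if, near each boundary point and after a rigid motion, it is the region above the graph of a function that is $L$-Lipschitz and $\lambda$-conical on a ball.
\end{defn}

\subsection{Classes of domains}

\begin{prop}\label{prop:criteria}
{\rm1)} If $\Omega$ has Lipschitz constant at most $L$ and satisfies \eqref{eq:square}, then $J_\varphi$ is bounded for its local graph functions. Hence $\Omega$ is of type $(L,\lambda)$ for every $\lambda$.

{\rm2)} There is a $c_n>0$ with the following property. Let $\varphi=\varphi_1+\varphi_2$ on $O$, where $\varphi_1$ is Lipschitz with $J_{\varphi_1}$ bounded, and $\varphi_2$ is Lipschitz on $\R^d$ with $\lambda\|\nabla\varphi_2\|_{BMO}^2\le c_n$. Then $\varphi$ is $\lambda$-conical on $O$.
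\end{prop}

\begin{proof}
1) Item 1) of Lemma \ref{lem:norms} and Fubini's theorem give
\[
J_\varphi(x,r)\le\int_{B_r(x)}\frac{E_x(y)^2}{|x-y|^{d+2}}\,dy .
\]
This is at most a constant times the integral in \eqref{eq:square} at $X=\hat x$.

2) As $E_x$ is linear in $\varphi$, we have $J_\varphi\le2J_{\varphi_1}+2J_{\varphi_2}$. So it suffices to consider $\varphi=\varphi_2$. In this proof the constants depend only on $n$. Let $m_t$ be a minimizing constant for $[\nabla\varphi]_{0,t}$. Then $|m_t-m_s|\le C[\nabla\varphi]_{0,s}$ for $s/2\le t\le s$. Inserting $m_t$ and $m_1$ in the formula
\[
E_0(y)=\int_0^1y\cdot\big(\nabla\varphi(ty)-\nabla\varphi(y)\big)\,dt,
\]
we obtain $\gamma(0,1)\le C\sum_{k\ge0}2^{-k}[\nabla\varphi]_{0,2^{-k}}$. By scaling and Minkowski's inequality,
\[
J_\varphi(x,r)\le C\int_0^r[\nabla\varphi]_{x,s}^2\,\frac{ds}s .
\]
For a dyadic cube $Q$ of side $\ell$, let $\beta_Q$ be the supremum of $[\nabla\varphi]_{x,s}$ over $x\in Q$ and $\ell/2\le s\le\ell$. Items 2) and 3) of Lemma \ref{lem:norms} imply that
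\[
\sum_{Q\subset Q_0}\beta_Q^2|Q|\le C\|\nabla\varphi\|_{BMO}^2|Q_0|
\]
for every dyadic cube $Q_0$. Thus the mean value and the dyadic $BMO$-norm of $\sum_{Q\subset Q_0}\beta_Q^21_Q$ on $Q_0$ are at most $C\|\nabla\varphi\|_{BMO}^2$. Up to a constant, this function dominates $J_\varphi(\cdot,r)$ on $Q_0$ if the side of $Q_0$ is at least $r$. The John--Nirenberg inequality completes the proof.
\end{proof}

\begin{rem}
Item 2) applies to functions with small Lipschitz constant, with $\varphi_1=0$. It also applies for every $\lambda$ if $\nabla\varphi\in VMO$, with $\varphi_1$ a mollification of $\varphi$. Finally, it shows that \emph{every} Lipschitz domain is of type $(L,\lambda)$ for some $\lambda>0$. In view of the counterexample in \cite{CS}, the requirement in Theorem \ref{thm:type} below that $\lambda$ be large cannot be dropped.
\end{rem}

We also record some elementary sufficient conditions for \eqref{eq:Kral}.

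\begin{prop}\label{prop:examples}
Let $\Omega$ be a bounded Lipschitz domain whose boundary is contained in finitely many sets $\Sigma$, each of which is

{\rm i)} a compact subset of a $C^{1,s}$ hypersurface, $0<s\le1$, or

{\rm ii)} the boundary of a convex body, or

{\rm iii)} a compact subanalytic set of dimension less than $n$.

\noindent Then \eqref{eq:Kral} holds.
\end{prop}

\begin{proof}
We estimate the integral over $\Gamma\cap\Sigma$. In case i), $\nu$ is normal to the hypersurface almost everywhere on $\Gamma\cap\Sigma$. Comparing $X$ with a nearest point of $\Sigma$, we get
\[
|(X-Y)\cdot\nu(Y)|\le\operatorname{dist}(X,\Sigma)+C_\Sigma|X-Y|^{1+s}.
\]
This suffices, because $|X-Y|\ge\operatorname{dist}(X,\Sigma)$ and $\sigma(\Gamma\cap\mathbf B_r(X))\le C_\Omega r^{n-1}$.

In the other cases we use the area formula. It identifies the integral with
\[
\int_{S^{n-1}}\#\{t>0;\ X+t\omega\in\Gamma\cap\Sigma\}\,d\omega .
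\]
The number of components of the intersection of $\Sigma$ with a line is bounded independently of the line. In case ii) the bound is $2$, and in case iii) this is Gabrielov's uniform finiteness theorem, see \cite[Section 3]{BiMi}. As $\Sigma$ is a Lebesgue null set, these components are points on almost every ray from $X$.
\end{proof}

\subsection{The spectral radius conjecture}

It remains to localize.

\begin{lem}\label{lem:cutoff}
Let $\varphi$ be $L$-Lipschitz and $2\lambda$-conical on $B_{5t}(0)$, with $\varphi(0)=0$. Then $\varphi$ agrees near $0$ with a $3L$-Lipschitz function that is $\lambda$-conical on $\R^d$.
\end{lem}

\begin{proof}
Choose $\chi\in C_c^\infty(B_{2t}(0))$ with $0\le\chi\le1$, $|\nabla\chi|\le1/t$ and $\chi=1$ near $0$. Then $\tilde\varphi=\chi\varphi$ is $3L$-Lipschitz. We mark the quantities belonging to $\tilde\varphi$ by a tilde and let constants depend on $t$ and $\chi$. For $|x-y|\le t$, the product rule gives $\tilde E_x(y)=\chi(x)E_x(y)+O(|x-y|^2)$. For all $x$ and $y$ we have $|\tilde E_x(y)|\le C+C|x-y|1_{B_{2t}(0)}(y)$. Hence $\tilde\gamma(x,r)\le\chi(x)\gamma(x,r)+Cr$ for $r\le t$, and $\tilde\gamma(x,r)^2\le C/r$ for $r\ge t$. It follows that
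\[
J_{\tilde\varphi}(x,r)\le2\cdot1_{B_{2t}(0)}(x)\,J_\varphi(x,\min\{r,t\})+C .
\]
For balls of radius $r\le t$ the required bound now follows from the hypothesis. For larger balls it follows from the integrability of $e^{2\lambda J_\varphi(\cdot,t)}$ over $B_{2t}(0)$.
\end{proof}

\begin{thm}\label{thm:type}
For $n\ge2$ and $L\ge1$ there are $\lambda>0$ and $\kappa<\frac12$ such that the essential spectral radius of $K$ on $L^2(\Gamma)$ is at most $\kappa$ for every bounded Lipschitz domain in $\R^n$ of type $(L,\lambda)$.
\end{thm}

\begin{proof}
Let $\lambda/2$ and $\kappa$ be the constants of Theorem \ref{thm:graph} for the Lipschitz constant $3L$. By Lemma \ref{lem:cutoff}, $\Gamma$ is covered by finitely many open patches, on each of which it coincides with the graph of a function $\varphi_i$ to which that theorem applies. Let $(\chi_i)$ be a subordinate Lipschitz partition of unity. Let $\tilde\chi_i$ be Lipschitz, compactly supported in the $i$-th patch, and equal to $1$ on the support of $\chi_i$.

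The commutators of $\tilde\chi_i$ with $K$ and with $K_{\varphi_i}$ are compact. Indeed, each kernel is the sum of a compactly supported, weakly singular kernel and a Hilbert--Schmidt kernel. Modulo compact operators we therefore have
\[
\chi_iK^k\equiv\chi_i(\tilde\chi_iK\tilde\chi_i)^k=\chi_i(\tilde\chi_iK_{\varphi_i}\tilde\chi_i)^k\equiv\chi_iK_{\varphi_i}^k\tilde\chi_i,\qquad k\ge1.
\]
So the essential norm of $K^k$ is at most $C\sum_i\|K_{\varphi_i}^k\|$. We take $k$-th roots and let $k\to\infty$.
\end{proof}

\begin{thm}\label{thm:main}
Let $\Omega\subset\R^n$, $n\ge2$, be a bounded Lipschitz domain that satisfies \eqref{eq:square}. This is the case, in particular, if it satisfies \eqref{eq:Kral}, and thus for all domains in Proposition \ref{prop:examples}. Then the essential spectral radius of $K$ on $L^2(\Gamma)$ is at most a number $\kappa<\frac12$ that depends only on $n$ and the Lipschitz constant of $\Omega$.

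If $\Gamma$ is connected, then $K^*$ has spectral radius less than $\frac12$ on the space $L^2_0(\Gamma)$ of functions with mean zero. Hence the Neumann series for $(\frac12\pm K^*)^{-1}$ converge in the operator norm of that space.
\end{thm}

\begin{proof}
Condition \eqref{eq:Kral} implies \eqref{eq:square}, since $|(X-Y)\cdot\nu(Y)|\le|X-Y|$. The first assertion follows from item 1) of Proposition \ref{prop:criteria} and Theorem \ref{thm:type}. For connected $\Gamma$, it is shown in \cite[Section 2]{CHPV} that the spectral radius of $K^*$ on $L_0^2(\Gamma)$ is less than $\frac12$ if and only if the essential spectral radius on $L^2(\Gamma)$ is.
\end{proof}

\end{document}
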